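\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\tri}{tri}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\polylog}{polylog}

\title{Beating Linear Sketches for the Spectral Norm in Row Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rows of an $n\times d$ matrix $X$ arrive one at a time in arbitrary
order, and we wish to approximate the spectral norm $\|X\|$ within a factor
$\alpha$ after one pass. A linear sketch of $X^TX$ does this with
$\tO(1+d^2/\alpha^8)$ bits. The known lower bound, $\Omega(d/\alpha^4)$, is
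the square root of that, and comes from the case in which $X^TX$ is diagonal.

We show that the diagonal case is the hardest one, up to logarithmic factors.
For every $\alpha\ge C\log d$, the space complexity is
$\widetilde\Theta(1+d/\alpha^4)$ bits. The algorithm runs the iterations of
the power method one after another inside a single pass, and a chaining
argument controls the error over the prefixes of the stream. The method also
gives
\begin{enumerate}
\item an estimate of the top eigenvalue of $X^TX$ with multiplicative error
$\polylog(1/\eps)$ and additive error $\eps\|X^TX\|_F$, in
$\eps^{-2}\polylog(1/\eps)\log(nd)$ bits;
\item a constant-factor approximation of the Schatten $p$-norm of $X$, for
every fixed real $p>2$, in $\tO(d)$ bits, and in $\tO(d^{1-2/p})$ bits when
$p$ is an even integer.
\end{enumerate}
\end{abstract}

\section{Introduction}

Large matrices are often produced one row at a time, with a row for each
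document, user or measurement. When the number $d$ of features is large, even
the $d\times d$ covariance matrix may not fit in memory. It is then a basic
question what can be learned about the spectrum in a single pass. The largest
singular value is the first quantity one asks for, and the Schatten norms, the
$\ell_p$ norms of the singular values, are the next.

Formally, the stream consists of the rows $x_1,\dots,x_n$ of a matrix $X$, and
we write $A=X^TX=\sum_t x_tx_t^T$. An $\alpha$-approximation of a norm is a
number that lies between the norm and $\alpha$ times the norm. If every row is
a standard basis vector, then $A$ is diagonal and its diagonal is the frequency
vector of an insertion-only stream. In that case $\|A\|$ is the largest
frequency and $\|A\|_F^2$ is the moment $F_2$. CountSketch~\cite{ccf} estimates
the largest frequency to within $\eps\sqrt{F_2}$ in $\tO(\eps^{-2})$ bits, so
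it gives an $\alpha$-approximation of $\|X\|$ in $\tO(1+d/\alpha^4)$ bits.
Multiparty set disjointness shows that $\Omega(d/\alpha^4)$ bits are
needed~\cite{cks}.

For general rows the known algorithms are quadratically worse. Following Andoni
and Nguyen~\cite{an}, Swartworth and Woodruff~\cite{sw} showed that the
eigenvalues of a symmetric matrix $A$ can be estimated to within $\eps\|A\|_F$
from $O(\eps^{-4})$ linear measurements, and that no linear sketch does better.
Since $\|A\|_F\le\sqrt d\,\|A\|$, this yields an $\alpha$-approximation of
$\|X\|$ from $O(1+d^2/\alpha^8)$ numbers. A linear sketch of $X$ itself needs
$\Omega(d^2/\alpha^4)$ measurements~\cite{lw-sketch}.

Row arrivals can make spectral problems easier. Frequent
Directions~\cite{liberty} is the best-known example. The closest work to ours
is by Price and Xun~\cite{px}. They showed that Oja's iteration finds the top
eigenvector of an adversarially ordered stream in $\tO(d)$ bits when the top
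two eigenvalues differ by a factor $C\log n\log d$. Kacham and
Woodruff~\cite{kw} reduced this factor to $C\log^2d$. These algorithms store a
vector in $\R^d$, so they do not reach sublinear space.

The gap is wider for Schatten norms. For even $p$, one-pass
$(1+\eps)$-approximation is possible with $O(d^{2-4/p})$ words~\cite{lnw}, and
with $O(d^{2-8/p})$ words when rows arrive whole~\cite{bcklwy}. Braverman,
Chestnut, Krauthgamer, Li, Woodruff and Yang~\cite{bcklwy} nearly characterized
the row model for sparse matrices; see also~\cite{lw-functions,bkks}. For dense
matrices and $p\ge8$, their sublinear-space algorithms need several passes. For
$p>2$ that is not an even integer, we know of no earlier one-pass algorithm
that achieves a constant factor in $d^{2-\Omega(1)}$ bits.

\subsection{Our Contributions}

Our main result brings the cost of detecting a heavy eigenvalue down from
$\eps^{-4}$ to about $\eps^{-2}$, the cost of detecting a heavy frequency.

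\begin{theorem}[Heavy eigenvalue]\label{thm:main}
For every $\eps\in(0,1/2]$ there is a one-pass algorithm for row streams that,
with probability at least $2/3$, outputs $\hat\lambda$ with
\[
\|A\|\le\hat\lambda\le O(\log^4(1/\eps))\,\|A\|+\eps\|A\|_F .
\]
It uses $\eps^{-2}\polylog(1/\eps)\log(nd)$ bits.
\end{theorem}

The factor $\eps^{-2}$ is necessary (Lemma~\ref{lem:lower}). We obtain the
following tight trade-off.

\begin{corollary}[Spectral norm]\label{cor:main}
There is a constant $C$ such that, for every $\alpha\ge C\log d$, the one-pass
space complexity of $\alpha$-approximating $\|X\|$ in a row stream is
$\widetilde\Theta(1+d/\alpha^4)$ bits.
\end{corollary}

Our starting point is the heavy hitters algorithm of Braverman, Chestnut, Ivkin
and Woodruff~\cite{bciw}. It runs the repetitions of CountSketch one after
another, on consecutive pieces of an insertion-only stream. Its analysis rests
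on a chaining inequality: cutting the stream at equal increments of $F_2$ shows
that the noise on all prefixes is controlled by the final value of $F_2$.

We treat the iterations of the power method in the same way. Suppose we knew
breakpoints that cut the stream into $k$ pieces, each carrying an equal share
of the top eigenvalue. We could multiply a random vector by the covariance of
the first piece, then by that of the second, and so on. If the vector is
compressed to $m$ coordinates by a fresh random projection in each round, the
noise should grow by about $\|A\|_F/\sqrt m$ per round, while the signal grows
by about $\|A\|/k$. So $m\approx\eps^{-2}$ coordinates should suffice.

In~\cite{bciw} the breakpoints are found by a timer that watches the heavy item
grow. We have no such timer, because the top eigenvector is hidden until it has
been amplified. Instead we \emph{sum over all choices of breakpoints}. This
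amounts to taking powers of $L$, the lower triangular half of the Gram matrix
$XX^T$. Since $L$ is triangular, any number of multiplications by $L$ can be
pipelined through one pass.

Three facts make this work. First, the sum over breakpoints does not cancel.
The symmetric part of $L$ is positive semidefinite, and a Landau--Kolmogorov
inequality then shows that $\|L^k\|\ge(\|A\|/2k)^k$. Second, the sum is not too
large. Chaining at equal increments of the squared Frobenius norm, as
in~\cite{bciw}, gives $\|L\|\le O(\log(1/\eps))\|A\|+\eps\|A\|_F$, with no
dependence on $n$ or $d$. Third, the compression noise of all rounds can be
tracked by a single potential, the Frobenius norm of a second-moment matrix.

Replacing $XX^T$ by $L$ also works for Schatten norms.

\begin{theorem}[Schatten norms]\label{thm:schatten}
For every real $p$ with $2<p\le\log d$ there is a one-pass algorithm for row
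streams that, with probability at least $2/3$, outputs an
$O\big(\sqrt{p^3/(p-2)}\big)$-approximation of $\|X\|_p$. It uses
$O(p^2d\log^2(nd))$ bits.
\end{theorem}

\begin{theorem}[Even Schatten norms]\label{thm:even}
For every fixed even $p\ge6$, an $O(p)$-approximation of $\|X\|_p$ can be
computed in one pass, with probability at least $2/3$, in
$\tO\big(d^{1-1/(2\lfloor p/4\rfloor)}\big)\le\tO(d^{1-2/p})$ bits.
\end{theorem}

Unlike the $(1+\eps)$-approximations cited above, these two theorems give only
a constant factor. We do not claim that their space is optimal. The lower bound
for $p>4$ is $\Omega(d^{1-4/p})$. We also leave open the case $p<2$, and
Corollary~\ref{cor:main} says nothing about $\alpha=o(\log d)$.

\paragraph{Outline}
Section~\ref{sec:prelim} fixes the model and notation. Section~\ref{sec:main}
proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}, using the Chaining
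Inequality of Section~\ref{sec:chaining} and the space accounting of
Section~\ref{sec:bits}. Section~\ref{sec:schatten} proves
Theorems~\ref{thm:schatten} and~\ref{thm:even}.

\subsection{Preliminaries}\label{sec:prelim}

The entries of $X$ are integers of absolute value at most $(nd)^{O(1)}$, and an
upper bound on $n$ is known. The stream is fixed in advance. The entries of a
row arrive consecutively, and the algorithm pays for any part of a row that it
keeps. It also pays for every random bit that it reads more than once. We
assume $d\ge16$ and $X\ne0$, since the other cases are easy. Logarithms are to
base two, and $\tO$ and $\widetilde\Theta$ hide factors $\polylog(nd)$.

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$, $\|\cdot\|_F$ and
$\|\cdot\|_p$ for the spectral, Frobenius and Schatten norms. The singular
values of $B$ are $s_1(B)\ge s_2(B)\ge\cdots$. The order $\preceq$ is the
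positive semidefinite order, and $\circ$ is the entrywise product. For an
$n\times n$ matrix $B$, let $\tri(B)$ keep the entries of $B$ below the
diagonal, halve the diagonal, and set the other entries to zero.

\begin{table}[h]
\centering
\begin{tabular}{|l|l||l|l|}\hline
$A=X^TX$ & covariance, $d\times d$ & $k$ & number of rounds\\\hline
$G=XX^T$ & Gram matrix, $n\times n$ & $m$ & compressed dimension\\\hline
$L=\tri(G)$ & so that $L+L^T=G$ & $K$ & number of possible weights\\\hline
$\lambda_1\ge\lambda_2\ge\cdots$ & eigenvalues of $A$ & $R$ & copies of each round\\\hline
\end{tabular}
\caption{Notation.}
\end{table}

The matrices $A$ and $G$ have the same nonzero eigenvalues, and so the same
norms. For $\lambda_j>0$, let $v_j$ and $u_j=Xv_j/\sqrt{\lambda_j}$ be
corresponding orthonormal eigenvectors of $A$ and $G$.

A \emph{sign matrix} is a matrix $\Pi\in\{\pm1/\sqrt m\}^{m\times d}$ with
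$8$-wise independent uniform entries. The matrix $\Delta=\Pi^T\Pi-I$ has zero
diagonal. Its entries above the diagonal are uncorrelated, with mean $0$ and
variance $1/m$. Hence, for every fixed $B$,
\begin{equation}\label{eq:var}
\E\Delta=0,\qquad \E\langle\Delta,B\rangle^2\le\tfrac2m\|B\|_F^2 .
\end{equation}
A polynomial $Q$ of degree at most two in $8$-wise independent uniform signs
satisfies Bonami's inequality $\E Q^4\le81(\E Q^2)^2$~\cite[Ch.~9]{od}. The
Paley--Zygmund inequality then gives
\begin{equation}\label{eq:pz}
\Pr\big(Q^2\ge\tfrac14\E Q^2\big)\ge\tfrac1{144}.
\end{equation}

\section{Spectral norm algorithm}\label{sec:main}

The building block is Round, Algorithm~\ref{alg:round}. Along with the row
$x_t$ it receives a number $w_t$, and it immediately emits a number $w'_t$. The
output of one Round can therefore be the input of another in the same pass.

\begin{algorithm}[h]
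\begin{algorithmic}
\Procedure{Round}{sign matrix $\Pi$, sequence $w$}
\State $z\gets0\in\R^m$
\For{$t=1,\dots,n$}
\State $y\gets\Pi x_t$
\State emit $w'_t=\langle y,\ z+\tfrac12w_ty\rangle$
\State $z\gets z+w_ty$
\EndFor
\EndProcedure
\end{algorithmic}
\caption{One compressed multiplication by $L$.}\label{alg:round}
\end{algorithm}

Define
\[
L_\Pi=\tri(X\Pi^T\Pi X^T),\qquad \Lambda^2=\|L\|^2+\tfrac2m\|G\|_F^2 .
\]

\begin{lemma}[Round Correctness]\label{lem:round}
Round emits $w'=L_\Pi w$, and $\E L_\Pi=L$. If $w$ is random and independent of
$\Pi$, then $W=\E ww^T$ and $W'=\E w'w'^T$ satisfy
$\|W'\|_F\le\Lambda^2\|W\|_F$.
\end{lemma}

\begin{proof}
The first two claims follow from the definitions and \eqref{eq:var}. Put
\[
z_t=\sum_{s<t}w_sx_s+\tfrac12w_tx_t=X^TD_tw,
\]
where $D_t$ is a fixed diagonal matrix with entries in $[0,1]$. Then
$w'_t=(Lw)_t+x_t^T\Delta z_t$, and the second term has mean zero given $w$. Let
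$Z_{st}=\E\langle z_s,z_t\rangle$. For every $c\in\R^n$, \eqref{eq:var} gives
\[
\E\Big(\sum_tc_t\,x_t^T\Delta z_t\Big)^2
\le\frac2m\,\E\Big\|\sum_tc_t\,x_tz_t^T\Big\|_F^2
=\frac2m\,c^T(G\circ Z)c .
\]
Therefore $0\preceq W'\preceq LWL^T+\frac2m\,G\circ Z$. The entries of $Z$ are
bounded uniformly over all prefixes:
\[
|Z_{st}|\le\max_t\E|z_t|^2=\max_t\langle D_tGD_t,W\rangle\le\|G\|_F\|W\|_F .
\]
So $\|G\circ Z\|_F\le\|G\|_F^2\|W\|_F$. Also
$\|LWL^T\|_F\le\|L\|^2\|W\|_F$. The Frobenius norm is monotone on positive
semidefinite matrices, which finishes the proof.
\end{proof}

\subsection{Description of Cascade}

Fix an integer $k\ge2$ and set
\[
m=2^k,\qquad K=40(k+1),\qquad R=\lceil144\ln K\rceil .
\]
A \emph{weight} is a uniformly random element of $\{1/K,2/K,\dots,1\}$.

A Thread feeds a random vector through $k$ rounds. In each round it combines
$R$ independent copies of Round with random weights, so that the noise is
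unlikely to cancel the signal. Cascade, Algorithm~\ref{alg:cascade}, takes the
inner product of two independent Threads. All subroutines run concurrently, and
all weights, sign vectors and sign matrices are independent of one another.

\begin{algorithm}[h]
\begin{algorithmic}
\Procedure{Cascade}{stream $x_1,\dots,x_n$}
\State $w\gets\textsc{Thread}$ and $w'\gets\textsc{Thread}$
\State accumulate $Y=\sum_tw_tw'_t$
\State \Return $\hat\lambda=\big((4K)^{2k+2}(2k)^{2k}|Y|\big)^{1/(2k+1)}$
\EndProcedure
\end{algorithmic}
\hrule
\begin{algorithmic}
\Procedure{Thread}{}
\State draw weights $\gamma_{0,r}$ and $8$-wise independent $g_r\in\{\pm1\}^d$, for $r\in[R]$
\State $w^{(0)}\gets Xg$, where $g=\sum_r\gamma_{0,r}g_r$
\For{$i=1,\dots,k$}
\State draw weights $\gamma_{i,r}$ and sign matrices $\Pi_{i,r}$, for $r\in[R]$
\State $w^{(i)}\gets\sum_r\gamma_{i,r}\,\textsc{Round}(\Pi_{i,r},w^{(i-1)})$
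\EndFor
\State \Return $w^{(k)}$, one entry for each row
\EndProcedure
\end{algorithmic}
\caption{Algorithm for the top eigenvalue.}\label{alg:cascade}
\end{algorithm}

Write $\tilde L_i=\sum_r\gamma_{i,r}L_{\Pi_{i,r}}$, and use primes for the
second Thread. Then
\[
Y=\big\langle\tilde L_k\cdots\tilde L_1Xg,\
\tilde L'_k\cdots\tilde L'_1Xg'\big\rangle .
\]

\subsection{Signal correctness}

A square matrix $B$ is \emph{accretive} if $y^TBy\ge0$ for all $y$. The matrix
$L$ is accretive because $y^TLy=\frac12y^TGy$. The last claim of the next lemma
is an inequality of Landau--Kolmogorov type. Such inequalities are classical
for accretive operators~\cite{kr,kato}, and we include a proof.

\begin{lemma}[Growth]\label{lem:growth}
Let $B$ be accretive and $\eta>0$. Then $(I+\eta B)^{-1}$ and
$T=\eta B(I+\eta B)^{-1}$ have spectral norm at most $1$, and $T$ is accretive.
For every unit vector $u$ and integer $k\ge1$,
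\[
|B^ku|\ge(|Bu|/k)^k .
\]
\end{lemma}

\begin{proof}
If $x=(I+\eta B)y$, then $|x|^2\ge|y|^2+|\eta By|^2$ and $Tx=\eta By$. This
gives invertibility and both norm bounds. Also
$x^TTx=\eta\,y^TBy+|\eta By|^2\ge0$.

For the last claim, assume $k\ge2$ and $Bu\ne0$. Since $B(I-T)=T/\eta$,
\[
B=B(I-T^{k-1})+BT^{k-1}
=\frac1\eta\sum_{i=1}^{k-1}T^i+\eta^{k-1}(I+\eta B)^{-(k-1)}B^k .
\]
Hence $|Bu|\le(k-1)/\eta+\eta^{k-1}|B^ku|$. Now take $\eta=k/|Bu|$.
\end{proof}

Since $|Lu_j|\ge u_j^TLu_j=\lambda_j/2$, the lemma gives
\begin{equation}\label{eq:growth}
|L^ku_j|\ge(\lambda_j/2k)^k .
\end{equation}

\begin{lemma}[No cancellation]\label{lem:cancel}
Let $Q_1,\dots,Q_R$ be independent, each a polynomial of degree at most two in
$8$-wise independent uniform signs, with $\E Q_r^2\ge\mu^2$ for some $\mu>0$.
Let $\gamma_1,\dots,\gamma_R$ be weights, independent of each other and of the
$Q_r$. Then $|\sum_r\gamma_rQ_r|\ge\mu/(4K)$ with probability at least $1-2/K$.
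\end{lemma}

\begin{proof}
By \eqref{eq:pz}, some $r$ has $|Q_r|\ge\mu/2$, except with probability
$(1-1/144)^R\le1/K$. Condition on all the $Q$'s and on all weights other than
that $\gamma_r$. The $K$ possible values of the sum are at least $\mu/(2K)$
apart, so at most one of them has absolute value below $\mu/(4K)$.
\end{proof}

\begin{lemma}[Signal Correctness]\label{lem:signal}
With probability at least $9/10$, Cascade returns $\hat\lambda\ge\lambda_1$.
\end{lemma}

\begin{proof}
Let $N=X^T(L^T)^kL^kX$. By \eqref{eq:growth},
\[
v_1^TNv_1=\lambda_1|L^ku_1|^2\ge\lambda_1^{2k+1}(2k)^{-2k}.
\]
We turn $v_1^TNv_1$ into $Y$ by $2k+2$ substitutions. We replace the left $v_1$
by $g$ and the right $v_1$ by $g'$. We then replace the $2k$ copies of $L$, one
at a time, by the corresponding $\tilde L_i$ or $\tilde L'_i$. At each step we
condition on the randomness substituted so far.

In each of the first two steps the current value is $\langle v_1,b\rangle$ for
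a fixed vector $b$. The new value is $\sum_r\gamma_rQ_r$ with
$Q_r=\langle g_r,b\rangle$, and $\E Q_r^2=|b|^2\ge\langle v_1,b\rangle^2$.

In each later step the current value is $a^TLb$ for fixed vectors $a,b$. The
new value is $\sum_r\gamma_rQ_r$ with $Q_r=a^TL_{\Pi_r}b$. This is a quadratic
polynomial in the entries of $\Pi_r$, and $\E Q_r^2\ge(\E Q_r)^2=(a^TLb)^2$.

By Lemma~\ref{lem:cancel}, each step shrinks the absolute value by a factor of
at most $4K$, except with probability $2/K$. The total failure probability is
at most $(2k+2)\cdot2/K=1/10$. Otherwise
$|Y|\ge(4K)^{-(2k+2)}(2k)^{-2k}\lambda_1^{2k+1}$, which is the claim.
\end{proof}

\subsection{Noise correctness}

\begin{lemma}[Noise Correctness]\label{lem:noise}
With probability at least $15/16$, Cascade returns
$\hat\lambda\le O(k^2\log k)\,\Lambda$.
\end{lemma}

\begin{proof}
Let $W_i=\E\,w^{(i)}(w^{(i)})^T$. Since $\E gg^T\preceq RI$, we have
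$W_0\preceq RG$. For any vectors $a_r$ and any weights,
\[
\Big(\sum_r\gamma_ra_r\Big)\Big(\sum_r\gamma_ra_r\Big)^T
\preceq R\sum_ra_ra_r^T .
\]
So Lemma~\ref{lem:round} gives $\|W_i\|_F\le R^2\Lambda^2\|W_{i-1}\|_F$.

The two Threads are independent and identically distributed, so
$\E Y^2=\|W_k\|_F^2$. By Markov's inequality, with probability at least
$15/16$,
\[
|Y|\le4\|W_k\|_F\le4R\,\|G\|_F\,(R\Lambda)^{2k}.
\]
The definition of $\Lambda$ gives $\|G\|_F\le2^{k/2}\Lambda$. Substituting,
\[
\hat\lambda^{2k+1}\le(8KkR\Lambda)^{2k+1}\cdot(8K/k)\,2^{k/2}.
\]
The $(2k+1)$-th root of $(8K/k)2^{k/2}$ is $O(1)$, and $KkR=O(k^2\log k)$.
\end{proof}

\subsection{Cascade correctness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eps\ge d^{-1/2}$. Indeed $d^{-1/2}\|A\|_F\le\|A\|$, so the
guarantee for $\eps=d^{-1/2}$ implies the guarantee for every smaller $\eps$.

The Chaining Inequality (Theorem~\ref{thm:chaining} below) with $M=2^k$ gives
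\[
\Lambda\le\|L\|+\sqrt{2/m}\,\|G\|_F\le(k+4)\|A\|+3\cdot2^{-k/2}\|A\|_F .
\]
By Lemmas~\ref{lem:signal} and~\ref{lem:noise}, there is an absolute constant
$C_1$ such that, with probability more than $2/3$,
\[
\|A\|\le\hat\lambda\le C_1k^3\log k\,\|A\|+C_1k^2\log k\cdot2^{-k/2}\|A\|_F .
\]
Let $k\ge2$ be the least integer for which $C_1k^2\log k\cdot2^{-k/2}\le\eps$.
Then $k=O(\log(1/\eps))$ and $m=2^k=O(\eps^{-2}k^5)$. The space bound follows
from Lemma~\ref{lem:bits}.
\end{proof}

The matching lower bounds are the standard reductions from set disjointness.

\begin{lemma}\label{lem:lower}
In one pass over a row stream, with success probability $2/3$:
\begin{enumerate}
\item an $\alpha$-approximation of $\|X\|_p$, for $4<p\le\infty$, requires
$\Omega(d^{1-4/p}/\alpha^4)$ bits;
\item an estimate with $\|A\|\le\hat\lambda\le\beta\|A\|+\eps\|A\|_F$, where
$\beta\ge1$ and $d\ge\beta^2/\eps^2$, requires $\Omega(\eps^{-2})$ bits.
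\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ players hold subsets of $[D]$. They are promised that the sets are
either pairwise disjoint, or share one element and are otherwise disjoint.
Deciding which case holds needs $\Omega(D/t)$ bits of communication in
total~\cite{cks,gronemeier,jayram}. Each player inserts the standard basis
vectors indexed by its set and passes on the memory. So an algorithm that
separates the two cases needs $\Omega(D/t^2)$ bits.

In the disjoint case $\|A\|\le1$, $\|A\|_F\le\sqrt D$ and $\|X\|_p\le D^{1/p}$.
In the other case $\|A\|=t$ and $\|X\|_p\ge\sqrt t$. For the first claim take
$D=d$ and $t=\lfloor\alpha^2d^{2/p}\rfloor+1$. For the second take
$D=\lfloor\beta^2/\eps^2\rfloor$ and $t=\lfloor2\beta\rfloor+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The lower bound is Lemma~\ref{lem:lower} with $p=\infty$. Let $C'$ be a large
constant. If $\alpha\ge C'\log^2d$, apply Theorem~\ref{thm:main} with
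$\eps=\min\{1/2,\ \alpha^2/(2\sqrt d)\}$. Both error terms are at most
$\frac12\alpha^2\|A\|$, so $\sqrt{\hat\lambda}$ is an $\alpha$-approximation of
$\|X\|$. The space is $\tO(1+d/\alpha^4)$.

If $C\log d\le\alpha<C'\log^2d$, apply Theorem~\ref{thm:schatten} with
$p=\log d$. Since $\|X\|\le\|X\|_{\log d}\le2\|X\|$, this gives an
$O(\log d)$-approximation in $\tO(d)=\tO(d/\alpha^4)$ bits.
\end{proof}

\section{Chaining Inequality}\label{sec:chaining}

Triangular truncation can increase the spectral norm of an $n\times n$ matrix
by a factor $\Theta(\log n)$~\cite{kp}. We replace the length of the stream in
this bound by a parameter of our choice. The breakpoints are chosen as in the
Chaining Inequality of~\cite{bciw}: the function $\phi$ below is the $F_2$ of a
prefix when the rows are basis vectors. The breakpoints appear only in the
analysis.

\begin{theorem}[Chaining Inequality]\label{thm:chaining}
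For every row stream and every integer $M\ge1$,
\[
\|L\|\le(\log M+4)\,\|A\|+\|A\|_F/\sqrt M .
\]
\end{theorem}

\begin{proof}
Let
\[
\phi(t)=\Big\|\sum_{s\le t}x_sx_s^T\Big\|_F^2=\sum_{s,s'\le t}G_{ss'}^2 .
\]
This function is nondecreasing, with $\phi(n)=\|A\|_F^2$. For an interval
$I=(a,b]$ we have $\|G_{I\times I}\|_F^2\le\phi(b)-\phi(a)$.

For $j\in[M]$, let $t_j$ be the first time at which
$\phi(t)\ge j\phi(n)/M$. Partition $[n]$ into the singletons $\{t_j\}$ and the
maximal intervals that contain no $t_j$. There are at most $2M+1$ pieces.

Consider first the diagonal blocks of $L$ in this partition. The block of a
singleton $\{t_j\}$ has norm at most $\|A\|/2$. On any other piece $I$, the
function $\phi$ increases by at most $\phi(n)/M$, so
\[
\|L_{I\times I}\|\le\|G_{I\times I}\|_F\le\|A\|_F/\sqrt M .
\]
The block diagonal part of $L$ thus has norm at most
$\|A\|/2+\|A\|_F/\sqrt M$.

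For the rest of $L$, place the pieces in order at the leaves of a binary tree
of depth $\lceil\log(2M+1)\rceil\le\log M+3$. Every remaining entry of $L$ lies
in exactly one submatrix $G_{J\times I}$, where $I$ and $J$ are the left and
right children of a node. The submatrices at one depth occupy disjoint rows and
disjoint columns, and each has norm at most $\|G\|$. So each depth contributes
at most $\|A\|$.
\end{proof}

For Schatten norms we use two further facts. The first is a classical theorem
of Matsaev, which shows that no logarithm is lost there.

\begin{theorem}[Matsaev; see {\cite[Ch.~III]{gk}}]\label{thm:matsaev}
There is an absolute constant $C_0$ such that, for every square matrix $B$ and
every $1<q<\infty$,
\[
\|\tri(B)\|_q\le C_0\frac{q^2}{q-1}\|B\|_q .
\]
\end{theorem}

The usual statement keeps the whole diagonal. The two forms are equivalent,
because taking the diagonal does not increase a Schatten norm.

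The second fact is the standard dyadic decomposition, written with random
signs.

\begin{lemma}\label{lem:dyadic}
Let $h=\lceil\log n\rceil$. There are random diagonal matrices
$D_\ell,D'_\ell$, for $0\le\ell\le h$, with entries in $[-1,1]$, such that
$\tri(B)=\sum_{\ell=0}^h\E[D_\ell BD'_\ell]$ for every $n\times n$ matrix $B$.
\end{lemma}

\begin{proof}
Pad $n$ to $2^h$ and give each dyadic interval an independent uniform sign. For
$\ell\ge1$ and each dyadic interval of length $2^\ell$, let $D_\ell$ equal its
sign on its right half and $0$ on its left half. Let $D'_\ell$ equal that sign
on the left half and $0$ on the right half. Then $\E[D_\ell BD'_\ell]$ keeps
exactly the entries $(t,s)$ with $s<t$ whose smallest common dyadic interval
has length $2^\ell$. Finally, let $D_0$ carry the signs of the singletons, and
put $D'_0=D_0/2$.
\end{proof}

\section{Randomness and precision}\label{sec:bits}

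The analysis uses only bounded independence, and Cascade can work in exact
arithmetic.

\begin{lemma}\label{lem:bits}
Cascade can be implemented in $O(k^2Rm\log(ndm))$ bits, including its random
bits and without storing a row.
\end{lemma}

\begin{proof}
Each sign matrix and each vector $g_r$ is generated from a seed of
$O(\log(md))$ bits, by evaluating a random polynomial of degree $7$ over a
field of characteristic two. There are $O(kR)$ seeds and weights.

The vectors $\sqrt m\,\Pi_{i,r}x_t$ and the numbers $\langle g_r,x_t\rangle$
have integer entries and are linear in $x_t$. They are accumulated as the
entries of $x_t$ arrive. At the end of the row we compute
$w^{(0)}_t,w^{(1)}_t,\dots,w^{(k)}_t$ in that order.

Each of the $2kR$ copies of Round stores $\sqrt m\,y$ and $\sqrt m\,z$. All
stored numbers are multiples of $(2mK)^{-O(k)}$ and have absolute value at most
$(ndm)^{O(k)}$. So each takes $O(k\log(ndm))$ bits. The final root is rounded
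up, to within a factor of two.
\end{proof}

\section{Schatten norms}\label{sec:schatten}

Throughout this section $q=p/2>1$, so that
$\|X\|_p^p=\|G\|_q^q=\sum_j\lambda_j^q$. For a vector $\xi$ of $4$-wise
independent uniform signs and a fixed square matrix $N$, we use the standard
facts
\begin{equation}\label{eq:hutch}
\E\,\xi^TN\xi=\tr N,\qquad \mathrm{Var}(\xi^TN\xi)\le2\|N\|_F^2 .
\end{equation}

\subsection{Every $p>2$}

Powers of $L$ give access only to integer moments. To reach the others we use
\[
T_\eta=\eta L(I+\eta L)^{-1}=I-(I+\eta L)^{-1},
\]
which responds to the part of the spectrum above $1/\eta$, and we add up the
responses at all scales. Forward substitution applies $T_\eta$ in one pass
(Algorithm~\ref{alg:filter}). The update is a damped Kaczmarz step, a
sign-reversed relative of the iteration in~\cite{px}.

\begin{algorithm}[h]
\begin{algorithmic}
\Procedure{Filter}{$\eta$, sequence $\xi$}
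\State $z\gets0\in\R^d$
\For{$t=1,\dots,n$}
\State $w_t\gets(\xi_t-\eta\langle x_t,z\rangle)/(1+\eta|x_t|^2/2)$
\State $z\gets z+w_tx_t$
\State emit $\xi_t-w_t$
\EndFor
\EndProcedure
\end{algorithmic}
\caption{Solve $(I+\eta L)w=\xi$ and emit $T_\eta\xi$.}\label{alg:filter}
\end{algorithm}

Let $k=\lceil(q+1)/2\rceil$, so that $1\le2k-q<3$. We know in advance a bound
$H=(nd)^{O(1)}$ with $1\le\lambda_1\le H$. Let $\mathcal S$ be the set of
powers of two in $[1/H,16d]$, and define
\[
N=\sum_{\eta\in\mathcal S}\eta^{-q}\,(T_\eta^k)^TT_\eta^k .
\]

\begin{lemma}[Filter Correctness]\label{lem:filter}
$\frac12\,8^{-q}(2k)^{-2k}\,\|G\|_q^q\le\tr N\le4\|L\|_q^q$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:growth}, $s_j(T_\eta)\le\min\{1,\eta s_j(L)\}$. H\"older's
inequality for Schatten norms gives
\[
\|T_\eta^k\|_F^2\le\|T_\eta\|_{2k}^{2k}\le\sum_j\min\{1,\eta s_j(L)\}^{2k}.
\]
For $s>0$, the sum of $\eta^{-q}\min\{1,\eta s\}^{2k}$ over all powers of two
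splits at $\eta=1/s$ into two geometric series. Each has ratio at most $1/2$
and largest term at most $s^q$. This proves the upper bound.

For the lower bound, fix $j$ with $\lambda_j\ge\lambda_1/(2d)$. Choose
$\eta\in\mathcal S$ with $4\le\eta\lambda_j<8$. We claim that
$|T_\eta u_j|\ge1/2$. Suppose not, and let
$y=(I+\eta L)^{-1}u_j=u_j-T_\eta u_j$. Then $|y|\le1$ and
$\langle y,u_j\rangle>1/2$, so
\[
\frac{\lambda_j}4<y^TGy=2y^TLy=\frac2\eta\langle y,T_\eta u_j\rangle<\frac1\eta .
\]
This contradicts $\eta\lambda_j\ge4$.

Since $T_\eta$ is accretive, Lemma~\ref{lem:growth} now gives
$|T_\eta^ku_j|\ge(2k)^{-k}$. Hence
$u_j^TNu_j\ge(\lambda_j/8)^q(2k)^{-2k}$. Sum this over the orthonormal vectors
$u_j$ with $\lambda_j\ge\lambda_1/(2d)$. The omitted eigenvalues contribute at
most $d(\lambda_1/2d)^q\le\lambda_1^q/2$ to $\|G\|_q^q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schatten}]
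Draw a sign vector $\xi\in\{\pm1\}^n$. For each $\eta\in\mathcal S$, feed it
through $k$ consecutive copies of Filter and accumulate $|T_\eta^k\xi|^2$. This
gives $\xi^TN\xi$. Since $N\succeq0$, \eqref{eq:hutch} bounds its variance by
$2(\tr N)^2$. The average of $O(1)$ independent copies is therefore within a
factor of two of $\tr N$, with probability at least $2/3$.

By Lemma~\ref{lem:filter} and Theorem~\ref{thm:matsaev}, the $q$-th root of the
average determines $\|G\|_q$ within a factor
\[
O\Big((2k)^{2k/q}\cdot\frac{q^2}{q-1}\Big)=O\Big(\frac{q^3}{q-1}\Big).
\]
Here we used $(2k)^{2k/q}\le(q+3)^{1+3/q}=O(q)$. Taking a square root and
rescaling gives the stated approximation of $\|X\|_p$.

It remains to control precision. Round each $w_t$ to a multiple of $2^{-b}$,
and update $z$ exactly with the rounded value. The computed $w$ then solves
$(I+\eta L)w=\xi+e$ with $|e|\le2^{-b}(nd)^{O(1)}$. Both $(I+\eta L)^{-1}$ and
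$T_\eta$ are contractions, so the error after $k$ Filters is at most
$k2^{-b}(nd)^{O(1)}$. Thus $(\xi^TN\xi)^{1/2}$ changes by at most
$2^{-b}(nd)^{O(q)}$. Lemma~\ref{lem:filter} gives $\tr N\ge(nd)^{-O(q)}$,
because $q\le\log d$ and $\lambda_1\ge1$. So $b=O(q\log(nd))$ suffices.

We store $O(k|\mathcal S|)=O(q\log(nd))$ vectors in $\R^d$, with $O(b)$ bits
per entry. The total is $O(p^2d\log^2(nd))$ bits.
\end{proof}

\subsection{Even $p$}

Now let $q\ge3$ be an integer, and set
\[
k=\lfloor q/2\rfloor,\qquad \theta=1-\frac1{2k},\qquad m=\lceil d^\theta\rceil .
\]
Let $U=I_n$ if $q$ is even, and $U=X$ if $q$ is odd. Draw a $4$-wise
independent sign vector $\xi$ and $2k$ independent sign matrices. With $2k$
copies of Round, compute
\[
Y=\big\langle L_{\Pi_k}\cdots L_{\Pi_1}U\xi,\
L_{\Pi'_k}\cdots L_{\Pi'_1}U\xi\big\rangle .
\]
Estimating a trace by a product of independent sketches is a known
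method~\cite{lnw,bcklwy}. The new point is that replacing $G$ by $L$ lets the
whole product be evaluated in one pass.

\begin{lemma}\label{lem:even}
With $h=\lceil\log n\rceil$,
\[
q^{-q}\|G\|_q^q\le\E Y\le(2C_0q)^q\|G\|_q^q,\qquad
\E Y^2\le O_q\big((h+1)^{2q}\big)\,\|G\|_q^{2q}.
\]
\end{lemma}

\begin{proof}
By independence, $\E Y=\|L^kU\|_F^2$. For the lower bound, apply $L^kU$ to the
orthonormal vectors $u_j$ if $q$ is even, or to the $v_j$ if $q$ is odd. By
\eqref{eq:growth}, $\E Y\ge(2k)^{-2k}\sum_j\lambda_j^q$. For the upper bound,
H\"older's inequality gives $\E Y\le\|L\|_q^{2k}\|G\|_q^{q-2k}$, and we apply
Theorem~\ref{thm:matsaev}.

For the second moment, normalize so that $\|X\|_p=1$. Write $Y=\xi^TN\xi$,
where $N$ depends on the sign matrices. By \eqref{eq:hutch},
\[
\E Y^2\le\E(\tr N)^2+2\,\E\|N\|_F^2 .
\]
Apply Lemma~\ref{lem:dyadic} to each of the $2k$ triangular factors of $N$,
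with independent diagonal matrices. This writes $N$ as a sum of $(h+1)^{2k}$
averages of matrices of the form
\[
N'=U^TD_0\,XS_1X^T\,D_1\,XS_2X^T\cdots XS_{2k}X^T\,D_{2k}U .
\]
Here the $D_i$ are diagonal contractions, and the $S_i=I+\Delta_i$ come from
the $2k$ independent sign matrices. By Minkowski's inequality, it suffices to
show that $\E(\tr N')^2$ and $\E\|N'\|_F^2$ are $O_q(1)$ for every fixed choice
of the $D_i$.

The product $N'$ has exactly $2q$ factors equal to $X$ or $X^T$. Expand every
$S_i$ as $I+\Delta_i$, and consider one of the $2^{2k}$ terms, with $j\le2k$
factors $\Delta$. If $j=0$, its trace and its Frobenius norm are at most $1$ in
absolute value, by H\"older's inequality.

If $j\ge1$, the factors $\Delta$ cut the term into $j+1$ deterministic
products, which we call arcs. For the trace, the first and last arcs merge,
leaving $j$ arcs. By \eqref{eq:var}, for fixed matrices $B$ and $B'$,
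\[
\E\|B\Delta B'\|_F^2\le\tfrac2m\|B\|_F^2\|B'\|_F^2,\qquad
\E(\tr\Delta B)^2\le\tfrac2m\|B\|_F^2 .
\]
Applying these one $\Delta$ at a time, each of the two second moments is at
most $(2/m)^j$ times the product of the squared Frobenius norms of its arcs.

An arc with $a$ factors $X$ or $X^T$ has squared Frobenius norm at most
\[
\|X\|_{2a}^{2a}\le d^{\max\{0,\,1-a/q\}} .
\]
Each such exponent is at most $\theta$. Indeed, $a\ge1$ when $q=2k$, and
$a\ge2$ when $q=2k+1$. So for the trace, the $j$ exponents sum to at most
$j\theta$.

For the Frobenius norm there are $j+1$ arcs. If one of them has $a\ge q$, its
exponent is zero and the sum is again at most $j\theta$. Otherwise, since the
values of $a$ add up to $2q$, the sum equals $(j+1)-2=j-1$. This is at most
$j\theta$ because $j\le2k$.

In every case the second moment is at most $(2d^\theta/m)^j\le2^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
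By Lemma~\ref{lem:even} and Chebyshev's inequality, the average of
$O_p((h+1)^p)$ independent copies of $Y$ is within a factor of two of $\E Y$,
with probability at least $2/3$. Its $q$-th root determines $\|G\|_q$ within a
factor $O(q^2)$, and hence $\|X\|_p$ within a factor $O(p)$. As in
Lemma~\ref{lem:bits}, each copy runs in exact arithmetic in $O_p(m\log(nd))$
bits. Finally, $k=\lfloor p/4\rfloor$, so $m=\lceil d^\theta\rceil$ gives the
stated bound.
\end{proof}

\end{document}
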